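\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Acyclic coefficient systems on arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\OK}{{\mathcal O}_K}
\newcommand{\rk}{{\rm rank}}
\newcommand{\tors}{{\rm tors}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}
\maketitle

\begin{abstract}
For a group $\Gamma$ and $r\ge1$ we give a criterion for the vanishing of $H_j(\Gamma,M)$ in degrees $j<r$ which is valid over any coefficient ring. We verify it for arithmetic groups, including cocompact ones, by means of the Tits building over a quadratic extension of the ground field. For every lattice in a real or $p$-adic simple group of rank $r\ge2$ and of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$, and for the lattices defined by hermitian forms, it follows that below degree $r$ the Betti numbers over any field and the logarithm of the torsion grow sublinearly in towers. In the $p$-adic case this determines the growth of homology in all degrees. We also obtain results of this kind for complex ball quotients uniformized by Drinfel'd's symmetric space.
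\end{abstract}

\begin{center} {\bf Introduction} \end{center}

Let $X$ be the Bruhat-Tits building of a simple group of rank $r$ over a $p$-adic field, let $\Gamma$ be a torsion free lattice in this group, and let $M$ be a $\Gamma$-module, that is, a locally constant coefficient system on the finite complex $\Gamma\backslash X$. We study the groups $H_j(\Gamma\backslash X,M)$ for $j<r$ when {\it no prime is inverted} in $M$. The same method applies to lattices in real groups.

On buildings of type $\widetilde{A}$, Grosse-Kl\"onne \cite{gk} proved acyclicity theorems over arbitrary rings. He used them to describe $\Z$-structures in the cohomology of Drinfel'd's symmetric space, and hence in the graded pieces of the cohomology of its projective quotients. The latter structures are cohomology groups of $\Gamma$, beginning with $H^j(\Gamma,\Z)$. By Garland \cite{gar} and Casselman \cite{cas} this group is finite for $0<j<r$, but their proofs need coefficients of characteristic zero. In fact the group need not vanish, since congruence subgroups have many finite abelian quotients. What one expects is asymptotic vanishing: if $\Gamma_n$ is a tower of normal subgroups of finite index $N_n$ with trivial intersection, then for every field $\Lambda$ and every $j<r$
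\begin{equation}\label{limit}
\lim_{n\to\infty}\frac{\dim_\Lambda H_j(\Gamma_n,\Lambda)}{N_n}=0
\qquad\mbox{and}\qquad
\lim_{n\to\infty}\frac{\log|H_j(\Gamma_n,\Z)_{\tors}|}{N_n}=0.
\end{equation}
The same is expected for lattices in simple real groups of rank $r$. For cocompact congruence lattices the second formula is the part below the rank of the conjecture of Bergeron and Venkatesh \cite{bv}. For $\Lambda=\Q$ the first limit is an $L^2$-Betti number \cite{lue}. For general groups it does depend on $\Lambda$, see \cite{aos}.

In degree one much is known. Ab\'ert, Gelander and Nikolov \cite{agn} proved (\ref{limit}) for right angled lattices. The first formula was proved for general real lattices of higher rank by Fr\k{a}czyk \cite{fra} if $\Lambda=\F_2$, and by Fr\k{a}czyk, Mellick and Wilkens \cite{fmw} for any $\Lambda$; see \cite{mel} for ${\rm SL}_n(\Q_p)$. In higher degrees the main result is that of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{abfg}. They use the rational Tits building and reach the degrees below the {\it rational} rank. For a cocompact lattice that building is empty, and to our knowledge (\ref{limit}) has not been known in any degree $2\le j<r$ for a cocompact lattice in a simple group.

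Our criterion ${\mathcal T}(r)$ asks for an action of $\Gamma$ on a simplicial complex without reduced homology below degree $r-1$, such that each stabilizer has an abelian normal subgroup which is not a torsion group. There may be infinitely many orbits. For $\Gamma$ of type $FP_r$ we deduce that there is a {\it finite} set $\Sigma\subset\Gamma$ of elements of infinite order such that $H_j(\Gamma,M)=0$ for $j<r$ whenever $1-\gamma$ is bijective on $M$ for all $\gamma\in\Sigma$. This exact statement has a quantitative consequence (Theorem \ref{krit}). If $\Gamma'\subset\Gamma$ has index $N$, and $c$ is the largest number of orbits of an element of $\Sigma$ on $\Gamma/\Gamma'$, then for $j<r$
$$\dim_\Lambda H_j(\Gamma',\Lambda)\le Cc,\qquad \log|H_j(\Gamma',\Z)_{\tors}|\le Cc\log(3N/c),$$
with $C$ independent of $\Gamma'$ and $\Lambda$. The use of such stabilizers, and of cutting long cycles into segments, is taken from \cite{abfg}; an algebraic version is in \cite{llmsu}. The theorem in \cite{abfg} assumes finitely many orbits, which our examples do not provide. We therefore replace the rebuilding of classifying spaces by a single contracting homotopy over a universal localization of $\Z\Gamma$.

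The main point is that cocompact arithmetic groups satisfy the criterion. Let $\G$ be a semisimple group over a number field $F$. We let an arithmetic subgroup act on the Tits building of $\G$ over a {\it quadratic extension} $E$ of $F$. If $\G$ is anisotropic over $F$, then each parabolic subgroup over $E$ is opposite to its Galois conjugate, so that their intersection is a Levi subgroup defined over $F$. This observation is classical in the theory of anisotropic groups, cf. \cite{wei}. If $E$ splits at the place where we view the lattice, then the centre of this Levi subgroup contains a unit of infinite order. At the other places $E$ is at our disposal, and the Hasse principle often allows us to make the $E$-rank equal to the full local rank. (Over local fields, and for coefficients in Banach spaces, complexes with Levi subgroups as stabilizers were used by Bader and Sauer \cite{basa}.)

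Our first application is a proof of (\ref{limit}) for all $j<r$ and for {\it every} lattice in a real, complex or $p$-adic simple group of rank $r\ge2$ and of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$ (Theorem \ref{haupt}). It holds equally for the lattices of type $A$ defined by hermitian forms, and for every lattice of type $D_n$, $n\ge5$, with a loss of at most two degrees. In the $p$-adic case the range $j<r$ is optimal. There the normalized Betti numbers converge in {\it all} degrees to limits independent of the field, and the torsion is subexponential in all degrees (Corollary \ref{padic}). We do not reach the full range for the lattices of type $A$ defined by division algebras, and we do not discuss the types $D_4$ and $E_6$.

The second application concerns the varieties $Y_n=\Gamma_n\backslash\Omega$ considered in \cite{gk}, where $\Omega$ is Drinfel'd's symmetric space of dimension $d\ge2$ and $\Gamma$ is defined by a hermitian form. These are compact quotients of the complex ball, so their real rank is one. We show that $H_1(Y_n,\Z)$ is generated by $o(N_n)$ elements, and that $\log|H_1(Y_n,\Z)|=o(N_n)$ if $d\ge3$ (Theorem \ref{ball}). For $d=2$, for instance for such covers of Mumford's fake projective plane, this gives the approximation theorem of \cite{lue} in every degree and over every field. The integral acyclicity theorem of \cite{gk} supplies a finite presentation which the proof needs.

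\section{The criterion}

Let $\Gamma$ be a group and $r\ge1$. We call a group {\it tame} if it has an abelian normal subgroup which contains an element of infinite order. Subgroups of finite index in a tame group are tame.

We say that $\Gamma$ satisfies ${\mathcal T}(r)$ if a subgroup of finite index in $\Gamma$ acts on a non empty simplicial complex $\Delta$ in such a way that the following holds:
\begin{itemize}
\item The reduced homology $\widetilde H_i(\Delta,\Z)$ vanishes for $i\le r-2$.
\item The stabilizer of each simplex is tame and fixes the vertices of that simplex.
\end{itemize}
Recall that $\Gamma$ is of type $FP_r$ if $\Z$ has a free resolution over $\Z\Gamma$ which is finitely generated in degrees $\le r$.

\begin{satz}\label{krit} Let $\Gamma$ be of type $FP_r$ and satisfy ${\mathcal T}(r)$. There are a finite non empty set $\Sigma\subset\Gamma$ of elements of infinite order and a constant $C$ such that for all $j<r$ we have:\\
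${\bf (a)}$ If $M$ is a $\Gamma$-module on which $1-\gamma$ is bijective for all $\gamma\in\Sigma$, then $H_j(\Gamma,M)=0$.\\
${\bf (b)}$ If $M$ is a finite dimensional representation of $\Gamma$ over any field, then
$$\dim H_j(\Gamma,M)\le C\max_{\gamma\in\Sigma}\dim M^{\gamma}.$$
${\bf (c)}$ Let $\Gamma'\subset\Gamma$ be a subgroup of finite index $N$ and put $c=\max_{\gamma\in\Sigma}|\langle\gamma\rangle\backslash\Gamma/\Gamma'|$. Then $H_j(\Gamma',\Z)$ is generated by at most $Cc$ elements, $\dim_\Lambda H_j(\Gamma',\Lambda)\le Cc$ for every field $\Lambda$, and
$$\log|H_j(\Gamma',\Z)_{\tors}|\le Cc\log(3N/c).$$
\end{satz}

We keep the hypotheses of \ref{krit} until its proof is complete.

\begin{lem}\label{exakt} Let $M$ be a $\Gamma$-module on which $1-\gamma$ is bijective for every $\gamma\in\Gamma$ of infinite order. Then $H_j(\Gamma,M)=0$ for $j<r$.
\end{lem}

{\sc Proof:} The subgroup acting on $\Delta$ may be taken to be normal in $\Gamma$. By the Hochschild-Serre spectral sequence we may then assume that it is $\Gamma$.

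Let $H\subset\Gamma$ be tame, let $A\subset H$ be abelian and normal, and let $\gamma\in A$ have infinite order. The homology of $\langle\gamma\rangle$ with values in $M$ consists of the kernel and the cokernel of $1-\gamma$, hence it is zero. Applying the spectral sequence to $\langle\gamma\rangle\subset A$ and then to $A\subset H$ we get $H_*(H,M)=0$.

Let $C_i$ be the group of $i$-chains of $\Delta$. It is a direct sum of modules $\Z[\Gamma/H]$ with $H$ tame. By Shapiro's lemma $H_*(\Gamma,C_i\otimes M)=0$. The first condition in ${\mathcal T}(r)$ gives an exact sequence of $\Gamma$-modules
$$0\longrightarrow Z\longrightarrow C_{r-1}\longrightarrow\ldots\longrightarrow C_0\longrightarrow\Z\longrightarrow0.$$
Its terms are free over $\Z$, so it stays exact when tensored with $M$. Dimension shifting gives $H_j(\Gamma,M)\cong H_{j-r}(\Gamma,Z\otimes M)$, which is zero for $j<r$.\\

Fix a resolution of $\Z$ by free right $\Z\Gamma$-modules whose term in degree $j\le r$ has finite rank $n_j$. For any left $\Gamma$-module $M$, the groups $H_j(\Gamma,M)$ with $j<r$ are computed by a complex of column vectors
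\begin{equation}\label{kompl}
M^{n_r}\stackrel{\partial_r}{\longrightarrow}M^{n_{r-1}}\longrightarrow\ldots\stackrel{\partial_1}{\longrightarrow}M^{n_0}\longrightarrow0,
\end{equation}
where the $\partial_j$ are matrices over $\Z\Gamma$ which do not depend on $M$.

For a subset $\Sigma\subset\Gamma$ let $R_\Sigma$ be the ring obtained from $\Z\Gamma$ by freely adjoining non commuting variables $u_\gamma$ for $\gamma\in\Sigma$. Thus a left $R_\Sigma$-module is a $\Gamma$-module together with arbitrary additive endomorphisms $u_\gamma$. Let $I_\Sigma\subset R_\Sigma$ be the two sided ideal generated by the elements
$$e_\gamma=1-u_\gamma(1-\gamma),\qquad e'_\gamma=1-(1-\gamma)u_\gamma\qquad(\gamma\in\Sigma).$$

\begin{lem}\label{homot} There are a finite non empty set $\Sigma$ of elements of infinite order and, for each $j<r$, an $n_j\times n_j$-matrix $f_j$ with entries in $I_\Sigma$ with the following property. For every left $R_\Sigma$-module $M$ and every cycle $z\in M^{n_j}$ of {\rm (\ref{kompl})}, the vector $f_jz$ is a cycle homologous to $z$.
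\end{lem}

{\sc Proof:} First let $\Sigma$ be the set of all elements of infinite order, and put $Q=R_\Sigma/I_\Sigma$. By \ref{exakt} the complex (\ref{kompl}) for $M=Q$ is exact in degrees $<r$. It is a complex of free right $Q$-modules. Hence, by induction on $j$ starting from $h_{-1}=0$, we find matrices $h_j$ over $Q$ with
$$\partial_{j+1}h_j+h_{j-1}\partial_j=1\qquad(0\le j<r).$$
Lift the $h_j$ to $R_\Sigma$ and put $f_j=1-\partial_{j+1}h_j-h_{j-1}\partial_j$. Each entry of $f_j$ is a finite sum of terms $ae_\gamma b$ and $ae'_\gamma b$ with $a,b\in R_\Sigma$. Only finitely many variables occur in these expressions and in the $h_j$, so we may shrink $\Sigma$ to a finite set. For a cycle $z$ we have $f_jz=z-\partial_{j+1}h_jz$.\\

We write $\|\cdot\|$ for the maximum norm on $\R^a$, and also for the corresponding operator norm.

\begin{lem}\label{schnitt} Let $\gamma$ be an $N\times N$ permutation matrix with at most $c$ cycles, and put $m=\lceil N/c\rceil$. There is an integral matrix $u$ with $\|u\|\le m$ such that $1-u(1-\gamma)$ and $1-(1-\gamma)u$ have rank at most $2c$.
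\end{lem}

{\sc Proof:} Cut each cycle, of length $L$ say, into $\lceil L/m\rceil$ segments of at most $m$ consecutive basis vectors. This produces at most $c+N/m\le2c$ segments. Let $\gamma_0$ kill the last vector of each segment and agree with $\gamma$ on the other basis vectors. Then $\gamma-\gamma_0$ has rank at most $2c$, and $\gamma_0^m=0$. Put $u=(1-\gamma_0)^{-1}=1+\gamma_0+\ldots+\gamma_0^{m-1}$. Then $\|u\|\le m$, and the two matrices in question are $u(\gamma-\gamma_0)$ and $(\gamma-\gamma_0)u$.

\begin{lem}\label{klein} Let $\partial:\Z^a\to\Z^b$ be a homomorphism. Every torsion element of the cokernel of $\partial$ has a representative $z$ with $\|z\|\le\|\partial\|$.
\end{lem}

{\sc Proof:} Any representative has the form $\partial y$ with $y\in\Q^a$. Replace the coordinates of $y$ by their fractional parts.\\

{\sc Proof of Theorem \ref{krit}:} Take $\Sigma$ and the $f_j$ from \ref{homot}, and fix expressions of the entries of the $f_j$ as sums of terms $ae_\gamma b$ and $ae'_\gamma b$. Let $C_1$ be the total number of these terms.

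In (a) let $u_\gamma$ act as $(1-\gamma)^{-1}$. Then $f_j$ acts as zero, so every cycle is a boundary.

In (b) choose a complement to the kernel of $1-\gamma$ and a complement to its image. Let $u_\gamma$ vanish on the second complement and map the image to the first complement, inversely to $1-\gamma$. Then $e_\gamma$ and $e'_\gamma$ have rank $\dim M^\gamma$. So $f_j$ has rank at most $C_1\max_\gamma\dim M^\gamma$. By \ref{homot}, $H_j(\Gamma,M)$ is a subquotient of the image of $f_j$. This proves (b), and the case $M=\Lambda[\Gamma/\Gamma']$ gives the assertion on $\Lambda$ in (c).

For the rest of (c) take $M=\Z[\Gamma/\Gamma']=\Z^N$, so that $H_j(\Gamma,M)=H_j(\Gamma',\Z)$, and let the $u_\gamma$ act by the matrices from \ref{schnitt}. Then $f_j$ acts by an integral matrix of rank $\rho\le2C_1c$. Hence $H_j(\Gamma',\Z)$ is generated by $\rho$ elements. The entries of $\partial_{j+1}$ and $f_j$ are fixed non commutative polynomials in group elements, which act with norm $1$, and (for $f_j$) in the $u_\gamma$, which act with norm at most $m$. So there is a constant $C_2\ge1$, independent of $\Gamma'$, with
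$$\|\partial_{j+1}\|\le C_2,\qquad \|f_j\|\le C_2m^{C_2}.$$
By \ref{klein} and \ref{homot}, each torsion class is represented by a vector of norm at most $C_2^2m^{C_2}$ in the image of $f_j$. The projection to a suitable set of $\rho$ coordinates is injective on this image. Therefore
$$|H_j(\Gamma',\Z)_{\tors}|\le(2C_2^2m^{C_2}+1)^{2C_1c}.$$
Since $c\le N$ we have $m\le3N/c$ and $\log(3N/c)\ge1$, and (c) follows.\\

A sequence of subgroups $\Gamma_n\subset\Gamma$ of finite index $N_n$ is called a {\it Farber sequence} if each $\gamma\in\Gamma$ of infinite order has $o(N_n)$ fixed points on $\Gamma/\Gamma_n$. The $\Gamma_n$ need not be nested or normal. A tower of normal subgroups of finite index with trivial intersection is an example.

\begin{kor}\label{farber} Let $\Gamma$ be as in \ref{krit} and let $(\Gamma_n)$ be a Farber sequence. For $j<r$ the group $H_j(\Gamma_n,\Z)$ is generated by $o(N_n)$ elements, and {\rm (\ref{limit})} holds, uniformly in $\Lambda$.
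\end{kor}

{\sc Proof:} For any $t\ge1$, the number of orbits of $\gamma$ on $\Gamma/\Gamma_n$ is at most $N_n/t$ plus the total number of fixed points of $\gamma,\ldots,\gamma^{t-1}$. Hence $c/N\to0$ in \ref{krit}(c).

\section{Arithmetic lattices}

Let $F$ be a number field and $S$ a finite set of places of $F$ containing the archimedean ones. Let $\G$ be a connected semisimple group over $F$. We use \cite{bt} for standard facts on parabolic subgroups. A complex place counts as split in every quadratic extension.

\begin{satz}\label{quadr} Let $E/F$ be a quadratic field extension in which some place of $S$ splits, and suppose $r=\rk_E\,\G\ge1$. Then every $S$-arithmetic subgroup $\Gamma\subset\G(F)$ satisfies ${\mathcal T}(r)$.
\end{satz}

{\sc Proof:} Let $\Delta$ be the Tits building of $\G$ over $E$. By the Solomon-Tits theorem (see \cite{bro}) it has the homotopy type of a wedge of spheres of dimension $r-1$. Its simplices are the proper parabolic subgroups of $\G_E$, and $\Gamma$ acts preserving types. It remains to show that $\Gamma\cap{\bf P}(E)$ is tame for each proper parabolic subgroup ${\bf P}$ of $\G_E$.

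Let ${\bf P}'$ be the conjugate of ${\bf P}$ under ${\rm Gal}(E/F)$. The group ${\bf P}\cap{\bf P}'$ is connected and contains a maximal torus of $\G$. It descends to an $F$-subgroup ${\bf H}$ of $\G$, and $\Gamma\cap{\bf P}(E)=\Gamma\cap{\bf H}(F)$. There are two cases.

Suppose that ${\bf H}$ is not reductive. The centre ${\bf Z}$ of its unipotent radical is a non zero vector group over $F$, normal in ${\bf H}$. Then $\Gamma\cap{\bf Z}(F)$ is infinite, torsion free, abelian, and normal in $\Gamma\cap{\bf H}(F)$, as required.

Now suppose that ${\bf H}$ is reductive, and let ${\bf Z}$ be its connected centre. Let $\Psi$ and $\Psi'$ be the sets of roots of ${\bf P}$ and ${\bf P}'$ with respect to a maximal torus of ${\bf H}$ over $\overline F$. The set $\Psi\cap\Psi'$ of roots of ${\bf H}$ is stable under $\alpha\mapsto-\alpha$. If $\alpha$ is a root of the unipotent radical of ${\bf P}$, then $\alpha\in\Psi$ and $-\alpha\notin\Psi$. Thus $\alpha\notin\Psi'$, which means that $-\alpha$ is a root of the unipotent radical of ${\bf P}'$. By symmetry the two radicals have opposite sets of roots.

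Let $\chi$ be the character of ${\bf H}_E$ given by the determinant of its action on the Lie algebra of the unipotent radical of ${\bf P}$. It is non trivial because ${\bf P}$ is proper, and so it is non trivial on ${\bf Z}$. By what we just saw, its conjugate under ${\rm Gal}(E/F)$ is $\chi^{-1}$. The Galois module $X^*({\bf Z})\otimes\Q$ therefore contains the sign character of $E/F$. It is semisimple, so its dual contains this character as well. This gives an $F$-homomorphism ${\bf T}\to{\bf Z}$ with finite kernel, where ${\bf T}$ is the norm one torus of $E/F$.

Let $S_E$ be the set of places of $E$ above $S$. By Dirichlet's theorem the $S_E$-units of norm one form a group of rank $|S_E|-|S|$, and this is positive since some place of $S$ splits. These units form an $S$-arithmetic subgroup of ${\bf T}(F)$, so a subgroup of finite index is mapped into $\Gamma$. Hence the centre of $\Gamma\cap{\bf H}(F)$ contains an element of infinite order.\\

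If the place $v$ splits in $E$, then $\rk_E\,\G\le\rk_{F_v}\G$. We show that equality can often be achieved. Recall that the rank of $\G$ over a field is the number of Galois orbits of distinguished vertices in its Tits index over that field. In type $D_n$ with $n\ge5$ we call the ends of the two short arms of the diagram the {\it spin vertices}. We say that $\G$ is {\it hermitian} if it is isogenous to ${\rm SU}(h)$, where $h$ is a non degenerate hermitian form relative to a quadratic field extension $F'/F$.

\begin{pro}\label{hasse} Let $\G$ be absolutely almost simple, let $v$ be a place of $F$ and put $r=\rk_{F_v}\G$. Suppose that one of the following holds:
\begin{description}
\item[(i)] $\G$ is of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$.
\item[(ii)] $\G$ is of type $D_n$ with $n\ge5$, and no spin vertex is distinguished over $F_v$.
\item[(iii)] $\G$ is hermitian.
\end{description}
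Then there is a quadratic field extension $E/F$, split at $v$, with $\rk_E\,\G=r$. For any $\G$ of type $D_n$ with $n\ge5$ there is such an extension with $\rk_E\,\G\ge r-2$.
\end{pro}

{\sc Proof:} If in (iii) the place $v$ splits in $F'$, take $E=F'$; then $\G_E$ is split. We exclude this case from now on.

Let $\Theta$ be the set of vertices which are distinguished over $F_v$, with the spin vertices removed in type $D_n$. The absolute Galois group of $F$ preserves $\Theta$, and has the same orbits on it as that of $F_v$. Indeed, in (i) and in type $D_n$ both groups fix $\Theta$ pointwise, and in (iii) both act through ${\rm Gal}(F'/F)$ and surject onto it. The number of orbits is $r$ in the cases (i)--(iii), and at least $r-2$ for any group of type $D_n$.

Let ${\mathcal P}$ be the variety of those parabolic subgroups whose Levi quotient has the complement of $\Theta$ as its diagram. It is a projective homogeneous variety over $F$. It suffices to find $E$, split at $v$, with ${\mathcal P}(E)\ne\emptyset$, for then all of $\Theta$ is distinguished over $E$.

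Now ${\mathcal P}$ has a point over $F_v$, and over every field over which $\G$ is quasi-split. So the set $T$ of places $w$ with ${\mathcal P}(F_w)=\emptyset$ is finite and does not contain $v$. We claim that for $w\in T$ there is a quadratic extension $E_w/F_w$ with ${\mathcal P}(E_w)\ne\emptyset$. If $w$ is archimedean then it is real, and we take $E_w=\C$. Let $w$ be finite.

In (i) the group $\G_{F_w}$ is an inner form of a split group. The centre of the simply connected covering is trivial or $\mu_2$. By Kneser's theorem \cite{kne}, such a form over a $p$-adic field is split as soon as its class in the second Galois cohomology of this centre vanishes. Every quadratic extension of $F_w$ kills $H^2(F_w,\mu_2)$.

In type $D_n$ the group $\G_{F_w}$ is isogenous to the special orthogonal group of a central simple algebra of degree $2n$ with orthogonal involution. This algebra has order at most two in the Brauer group, so it is split by any quadratic extension $E_w$. Over $E_w$ we obtain a quadratic form in $2n$ variables. Its Witt index is at least $n-2$, since forms in five variables over $E_w$ are isotropic. So all vertices other than the spin vertices are distinguished over $E_w$.

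In (iii) the place $w\in T$ does not split in $F'$, and we take $E_w=F'\otimes_FF_w$. This proves the claim.

By weak approximation there is an $a\in F^\times$ which is a square in $F_v$, which satisfies $F_w(\sqrt a)\cong E_w$ for $w\in T$, and which is a non square at one further place. Then ${\mathcal P}$ has points over all completions of the field $E=F(\sqrt a)$. Projective homogeneous varieties over number fields satisfy the Hasse principle (Harder \cite{har}, see also \cite{bor}). Hence ${\mathcal P}(E)\ne\emptyset$.\\

Now let $K$ be $\R$, $\C$ or a finite extension of $\Q_p$. Let $\G_0$ be a connected absolutely almost simple group over $K$ of $K$-rank $r\ge2$, and let $\Gamma\subset\G_0(K)$ be a lattice. By the arithmeticity theorem of Margulis \cite{mar} there are a number field $F$, a place $v$ with $F_v\cong K$, and an $F$-group $\G$ which is isogenous to $\G_0$ over $F_v$, such that a subgroup of finite index in $\Gamma$ is isomorphic to an $S$-arithmetic subgroup of $\G(F)$. Here $S$ consists of $v$ and the archimedean places. We call $\Gamma$ {\it hermitian} if $\G$ is.

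\begin{satz}\label{haupt} Suppose that $\G_0$ is of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$, or that it is of type $D_n$, $n\ge5$, without distinguished spin vertex, or that $\Gamma$ is hermitian. Then the conclusions of \ref{krit} hold for $\Gamma$ and all $j<r$. In particular {\rm (\ref{limit})} holds for all $j<r$ along every Farber sequence, and along every sequence of normal subgroups whose finite indices tend to infinity. For arbitrary $\G_0$ of type $D_n$, $n\ge5$, the same is true for $j<r-2$.
\end{satz}

{\sc Proof:} By Borel and Serre \cite{bs} the group $\Gamma$ is of type $FP_i$ for all $i$. So \ref{quadr} and \ref{hasse} allow us to apply \ref{krit} and \ref{farber}. By the normal subgroup theorem \cite{mar}, the normal closure of an element of infinite order has finite index in $\Gamma$. Such an element therefore lies in no normal subgroup of large index. This shows that the sequences of normal subgroups in the statement are Farber sequences.\\

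For example, \ref{haupt} applies in the full range to all lattices in the groups ${\rm Sp}_{2n}(\R)$, ${\rm Sp}(a,b)$, ${\rm SO}(a,b)$ with $a+b$ odd, and ${\rm Sp}_{2n}(\Q_p)$, whenever the rank is at least two. It applies to the cocompact hermitian lattices in ${\rm SL}_n(\R)$, ${\rm SU}(a,b)$ and ${\rm PGL}_n(\Q_p)$ under the same condition.

We also get rates of convergence. Suppose that $\Gamma\subset{\rm GL}_a(\Z_\ell)$ for a prime $\ell$, and let $\Gamma_n$ be the kernel of reduction modulo $\ell^n$. An element of infinite order has a power $1+\ell^tA$ with $t\ge2$ and $A\not\equiv0$ modulo $\ell$. Its order in $\Gamma/\Gamma_n$ is then at least $\ell^{n-t}$. Hence, in the range of \ref{haupt}, the two quotients in (\ref{limit}) are $O(\ell^{-n})$ and $O(n\ell^{-n})$.

\begin{kor}\label{padic} Let $K$ be $p$-adic and let $X$ be the building of $\G_0$. Let $\Gamma$ be torsion free and satisfy one of the hypotheses in the first sentence of \ref{haupt}. For every Farber sequence, every field $\Lambda$ and every $j\ge0$ we have $\log|H_j(\Gamma_n\backslash X,\Z)_{\tors}|=o(N_n)$ and
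$$\lim_{n\to\infty}\frac{\dim_\Lambda H_j(\Gamma_n\backslash X,\Lambda)}{N_n}=\left\{\begin{array}{cl}|\chi(\Gamma\backslash X)|&\mbox{if } j=r,\\0&\mbox{if } j\ne r.\end{array}\right.$$
\end{kor}

{\sc Proof:} The group $\Gamma$ acts freely and cocompactly on the contractible complex $X$ of dimension $r$. So \ref{haupt} settles the degrees $j<r$. There is no homology above degree $r$, and no torsion in degree $r$. The remaining Betti number is determined by $\chi(\Gamma_n\backslash X)=N_n\chi(\Gamma\backslash X)$.

\section{$p$-adically uniformized varieties}

Let $K$ be a finite extension of $\Q_p$ with ring of integers $\OK$, prime element $\pi$ and residue field of order $q$. Let $d\ge2$, let $G={\rm PGL}_{d+1}(K)$, and let $X^j$ be the set of $j$-simplices of the building $X$ of $G$. Let $\Omega$ be Drinfel'd's symmetric space of dimension $d$. As in \cite{gk} we index the hyperplanes removed from projective space by the set $\mathbb{P}=\mathbb{P}(K^{d+1})$ of lines in $K^{d+1}$.

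Let $\Gamma\subset G$ be a torsion free lattice and $(\Gamma_n)$ a Farber sequence in $\Gamma$. The quotients $Y=\Gamma\backslash\Omega$ and $Y_n=\Gamma_n\backslash\Omega$ are smooth projective varieties over $K$. We regard them as complex manifolds through an embedding $K\subset\C$. Hermitian lattices exist for all $K$ and $d$: take $F$ totally real with $F_v\cong K$, take $F'$ totally imaginary and split at $v$, and take $h$ totally definite. The corresponding varieties are compact quotients of the complex ball, see \cite{var}. Mumford's fake projective plane \cite{mum} is an example, with $K=\Q_2$ and $F'=\Q(\sqrt{-7})$.

\begin{satz}\label{ball} Let $\Gamma$ be hermitian. Then the finite group $H_1(Y_n,\Z)$ is generated by $o(N_n)$ elements. If $d\ge3$ then moreover $\log|H_1(Y_n,\Z)|=o(N_n)$.
\end{satz}

The contribution of $H_1(\Gamma_n,\Z)$ is controlled by \ref{haupt}. We have to bound the contribution of the cohomology of $\Omega$. Let $V$ be the group of locally constant functions $\mathbb{P}\to\Z$, and let $\overline V$ be its quotient by the constants. A vertex $x=[L]$ of $X$ defines a reduction map $\mathbb{P}\to\mathbb{P}(L/\pi L)$. Let $V_x\subset V$ consist of the functions which factor through it, and put $V_\sigma=\bigcap_{x\in\sigma}V_x$ for a simplex $\sigma$.

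Let $B$ be the subset $\OK^d$ of the standard affine chart $K^d\subset\mathbb{P}$. It is a fibre of the reduction map at some vertex $x_0$. Let $J\subset G$ be the stabilizer of the pair $(x_0,B)$, a compact open subgroup. Then $\bigoplus_{x\in X^0}V_x=\Z[G/J]$, and $gJ$ is mapped to the characteristic function of $gB$ in $V$. Any coset of any lattice in an affine chart has the form $gB$. In particular these functions generate $V$.

\begin{lem}\label{pres} The sequence $\bigoplus_{\sigma\in X^1}V_\sigma\to\bigoplus_{x\in X^0}V_x\to V\to0$ is exact.
\end{lem}

{\sc Proof:} Let $C_\bullet$ be the chain complex of the coefficient system $(V_\sigma)$. It consists of free abelian groups. We must show that the surjection $H_0(C_\bullet)\to V$ is injective. The group $V_x$ is the group of invariants of the principal congruence subgroup of level one at $x$. So the resolution theorem of Schneider and Stuhler \cite{ss93} says that our map is bijective after tensoring with $\C$. It remains to see that $H_0(C_\bullet)$ is torsion free.

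For a prime $\ell$, the system $(\Hom(V_\sigma,\F_\ell))$ is the degree one part of the system of Orlik-Solomon algebras which is denoted $\widetilde A$ in \cite{gk}, for the arrangement $\mathbb{P}$ and the ring $\F_\ell$. Indeed, both are the free module on $\mathbb{P}$ modulo the differences of points with the same reduction at some vertex of $\sigma$. By \cite{gk} Corollary 2.7 this system has no cohomology in positive degrees, also for $\ell=p$. The universal coefficient theorem gives ${\rm Ext}^1_\Z(H_0(C_\bullet),\F_\ell)=0$. Hence $H_0(C_\bullet)$ has no $\ell$-torsion.\\

The next proof rests on the fact that many of the sets $gB$ are unions of members of one small partition. It is a counting argument in the spirit of Shearer's entropy inequality, and it works for any torsion free lattice $\Gamma$.

\begin{pro}\label{coinv} The group $A_n=H_0(\Gamma_n,\overline V)$ is generated by $o(N_n)$ elements. If $d\ge3$ then $\log|(A_n)_{\tors}|=o(N_n)$.
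\end{pro}

{\sc Proof:} Put $Z=\Gamma_n\backslash G/J$. Since $\Gamma$ acts freely on $G/J$, the number $|Z|$ is a constant multiple of $N_n$. By \ref{pres} the kernel of $\Z[G/J]\to\overline V$ is finitely generated over $\Z\Gamma$. Hence $A_n$ is the cokernel of a map $\Z^a\to\Z[Z]$ whose norm is bounded by a constant $C$ independent of $n$. Write $b_z\in A_n$ for the image of $z\in Z$. By \ref{klein} each torsion element of $A_n$ is of the form
\begin{equation}\label{summe}
\sum_{z\in Z}a_zb_z\qquad\mbox{with } a_z\in\Z,\ |a_z|\le C.
\end{equation}

Fix $s\ge1$ and consider the lattices
$$\pi^s\OK^d+\OK\,\pi^{s-i}(1,y_2,\ldots,y_d)\qquad(0\le i\le s,\ \ y_2,\ldots,y_d\in\OK/\pi^i).$$
They are pairwise distinct. For given $i$ there are $q^{(d-1)i}$ of them, each of index $q^{ds-i}$ in $B$. For each coset in $B$ of each of these lattices choose one $g\in G$ such that the coset is $gB$. Let $\Phi$ be the set of the chosen elements. They are distinct modulo $J$, and
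$$\theta:=\frac{q^{ds}}{|\Phi|}=\Big(\sum_{i=0}^sq^{(d-2)i}\Big)^{-1}.$$
Thus $\theta\to0$ for $s\to\infty$, and if $d\ge3$ then also $\theta\log|\Phi|\to0$. Each $gB$ with $g\in\Phi$ is a union of some of the $q^{ds}$ cosets of $\pi^s\OK^d$ in $B$.

For $x\in G$ put $Z_x=\{\Gamma_nxgJ\,|\,g\in\Phi\}\subset Z$. Give $\Gamma_n\backslash G$ its invariant probability measure, and let $\beta_n$ be the measure of the set where $|Z_x|<|\Phi|$. We claim that $\beta_n\to0$. Let $D$ be a relatively compact measurable fundamental domain for $\Gamma$ in $G$, and write $x=\gamma y$ with $\gamma\in\Gamma$ and $y\in D$. If $|Z_x|<|\Phi|$, then the coset $\Gamma_n\gamma$ is fixed under right multiplication by a non trivial element of the finite set $\Gamma\cap D\Phi J\Phi^{-1}D^{-1}$. These elements have infinite order, so the Farber property gives the claim.

Fix $\delta>0$ and let $n$ be so large that $\beta_n\le\delta/2$. For fixed $g$ the point $\Gamma_nxgJ$ is uniformly distributed in $Z$. Hence for any subset $I\subset Z$ with $|I|\ge\delta|Z|$ we have
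$$\int_{\Gamma_n\backslash G}|Z_x\cap I|\,dx\ \ge\ |\Phi|\Big(\frac{|I|}{|Z|}-\beta_n\Big)\ \ge\ \frac{\delta|\Phi|}{2}.$$
So some $Z_x$ contains at least $\delta|\Phi|/2$ elements of $I$. Applying this repeatedly to the set of elements not yet covered, we obtain a partition $Z=I_0\sqcup I_1\sqcup\ldots\sqcup I_t$ and elements $x_1,\ldots,x_t\in G$ with
$$|I_0|\le\delta|Z|,\qquad I_i\subset Z_{x_i}\ \ (1\le i\le t),\qquad t\le\frac{2|Z|}{\delta|\Phi|}.$$

For $i\ge1$ any sum $\sum_{z\in I_i}a_zb_z$ is the image in $A_n$ of $x_i\varphi$, where $\varphi\in V$ is supported in $B$ and constant on the cosets of $\pi^s\OK^d$. Such functions form a group of rank $q^{ds}$. Therefore $A_n$ is generated by at most $(\delta+2\theta/\delta)|Z|$ elements. If $|a_z|\le C$ for all $z$, then $\varphi$ can be taken with $|\varphi|\le C|\Phi|$. Counting the possible values of (\ref{summe}) we get
$$\log|(A_n)_{\tors}|\le\Big(\delta\log(2C+1)+\frac{2\theta}{\delta}\log(2C|\Phi|+1)\Big)|Z|.$$
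Divide both estimates by $|Z|$. Let first $n\to\infty$, then $s\to\infty$, and finally $\delta\to0$.\\

{\sc Proof of Theorem \ref{ball}:} For every integer $t\ge1$ there is a $G$-equivariant isomorphism
$$H^1_{\mbox{\scriptsize\'et}}(\Omega_{\C_p},\Z/t)\cong\Hom(\overline V,\Z/t).$$
This is due to Schneider and Stuhler \cite{ss91} for $t$ prime to $p$, and to Colmez, Dospinescu and Nizio{\l} \cite{cdn} for powers of $p$. The spectral sequence of the covering $\Omega\to Y_n$, together with the comparison of \'etale and singular cohomology, therefore gives an exact sequence
$$0\longrightarrow\Hom(H_1(\Gamma_n,\Z),\Z/t)\longrightarrow\Hom(H_1(Y_n,\Z),\Z/t)\longrightarrow\Hom(A_n,\Z/t).$$
Let $t$ run through the primes. We see that the minimal number of generators of $H_1(Y_n,\Z)$ is at most the sum of those of $H_1(\Gamma_n,\Z)$ and of $A_n$. By \ref{haupt}, \ref{farber} and \ref{coinv} this sum is $o(N_n)$.

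Since $d\ge2$ we have $H^1(\Gamma_n,\Q)=0$ and $H^0(\Gamma_n,\Hom(\overline V,\Q))=0$, by \cite{ss91} \S5. So $H_1(\Gamma_n,\Z)$ and $A_n$ are finite. Using all $t$ we get
$$|H_1(Y_n,\Z)|\le|H_1(\Gamma_n,\Z)|\cdot|A_n|.$$
Now \ref{haupt} and \ref{coinv} give the last assertion.

\begin{kor} Let $d=2$ and let $\Gamma$ be hermitian. For every field $\Lambda$ the quotient $\dim_\Lambda H_j(Y_n,\Lambda)/N_n$ tends to the topological Euler characteristic $\chi(Y)$ if $j=2$, and to zero if $j\ne2$.
\end{kor}

{\sc Proof:} The $Y_n$ are connected, and $N_n\to\infty$. So the degrees $0$ and $1$ are settled by \ref{ball}. Poincar\'e duality gives the degrees $3$ and $4$, and the equality $\chi(Y_n)=N_n\chi(Y)$ gives the degree $2$.

\end{document}
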